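\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm,enumerate,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proofof}[1]{{\medbreak\noindent\em Proof of #1. }}{\hfill\qed\medbreak}

\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\D{{\mathbb D}}
\newcommand\cN{{\mathcal N}}
\newcommand\cB{{\mathcal B}}
\newcommand\norm[1]{\|#1\|}
\def\eps{\epsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Sublinear Eigenvalue Multiplicity on Riemannian Surfaces\\ and in Weighted Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, for every Riemannian metric on a closed orientable surface of genus $g\geq 2$, the first nonzero eigenvalue of the Laplacian has multiplicity $O(g/\log g)$. For general metrics the best previous bound was $2g+3$, due to S\'evennec. Letrouit and Machado proved $O(g/\log\log g)$ assuming pinched negative curvature and a lower bound on the injectivity radius.

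The proof starts from a structure theorem. If the Laplacian has at most $k$ eigenvalues below $\lambda$, then the surface can be covered by $O(g+k)$ conformal discs together with a set of necks. Moreover, the discs near which the Dirichlet problem at $\lambda$ fails to be positive are covered by $k+1$ balls of a bounded degree graph. We then bound the dimension of the eigenspace by treating each disc as a single point, with a weight that is determined by a fixed point equation.

The same argument shows that, in a connected $n$-vertex graph of maximum degree $d$ with arbitrary positive edge weights, the second largest adjacency eigenvalue has multiplicity $O(n\log d/\log n)$. For unweighted graphs of bounded degree this improves the $O(n/\log\log n)$ bound of Jiang, Tidor, Yao, Zhang and Zhao.
\end{abstract}

\section{Introduction}

We study the multiplicity of low eigenvalues of surfaces and graphs. Let $\Sigma$ be a closed, connected, orientable surface of genus $g$ with a smooth Riemannian metric, and let
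$$0=\lambda_0<\lambda_1\leq\lambda_2\leq\ldots$$
be the eigenvalues of its Laplacian. We write $m_k(\Sigma)$ for the dimension of the eigenspace of $\lambda_k$. The question is how large $m_1(\Sigma)$ can be as a function of $g$.

Cheng \cite{Che76} showed that the genus alone bounds $m_1$. Besson \cite{Bes80} proved $m_1\leq 4g+3$, Nadirashvili \cite{Nad87} improved the additive constant, and S\'evennec \cite{Sev02} proved $m_1\leq 2g+3$. These arguments study nodal sets, and they also apply to Schr\"odinger operators. In the other direction, Colbois and Colin de Verdi\`ere \cite{CC88} constructed hyperbolic surfaces with $m_1=\Omega(\sqrt g)$. Colin de Verdi\`ere \cite{Col86,Col87} conjectured that the largest multiplicity is one less than the chromatic number of the surface, which is of order $\sqrt g$. The exact formula fails in genus $10$ and $17$ \cite{FGPP23}. The order of growth is unknown and, to our knowledge, it has been open whether the maximum of $m_1$ over all metrics is $o(g)$.

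The first sublinear bound came from graph theory. In their work on equiangular lines, Jiang, Tidor, Yao, Zhang and Zhao \cite{JTYZZ21} proved that the second largest adjacency eigenvalue of a connected graph of bounded degree has multiplicity $O(n/\log\log n)$. They delete a sparse net of vertices and count closed walks in what remains. For the normalized adjacency matrix, McKenzie, Rasmussen and Srivastava \cite{MRS21} proved the bound $n/\log^{1/5-o(1)}n$, and they obtained the exponent $1/4$ for a class of regular graphs. Letrouit and Machado \cite{LM24} carried the method of \cite{JTYZZ21} over to surfaces. They proved $m_1=O(g/\log\log g)$ when the curvature lies between two negative constants and the injectivity radius is bounded below. He, Wu and Zhang \cite{HWZ25} proved $m_1=o(g)$ for hyperbolic surfaces with $o(g)$ short closed geodesics.

These sublinear bounds come from trace estimates, which count all the eigenvalues in a window. This limits them in two ways. Haiman, Schildkraut, Zhang and Zhao \cite{HSZZ22} constructed graphs of bounded degree with $\Omega(n/\log\log n)$ eigenvalues within $O(1/\log n)$ of the second one. On a surface with an arbitrary metric, the number of eigenvalues near $\lambda_1$ is not bounded in terms of the genus at all, as one sees by attaching many small bubbles through long necks.

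\subsection{Our Results}

We obtain a sublinear bound with no assumption on the metric.

\begin{theorem}
\label{thm:surface}
There is a universal constant $C$ such that, for every closed connected orientable Riemannian surface $\Sigma$ of genus $g\geq 2$ and every $k\geq1$,
$$ m_k(\Sigma)\leq C\cdot\frac{g+k}{\log(2+g/k)}.$$
In particular, $m_1(\Sigma)=O(g/\log g)$.
\end{theorem}

Thus $m_k=o(g)$ whenever $k=o(g)$. The theorem improves the rate of \cite{LM24} for the surfaces considered there, and it covers all hyperbolic surfaces. It does not reach the conjectured order $\sqrt g$. It also does not cover Schr\"odinger operators with arbitrary potentials, because we use that positive eigenfunctions are superharmonic.

In graphs we can allow arbitrary weights and an arbitrary potential.

\begin{theorem}
\label{thm:graph}
There is a universal constant $C$ such that the following holds. Let $G$ be a connected graph with $n$ vertices and maximum degree at most $d$, where $d\geq 2$. Let $A$ be a real symmetric matrix such that, for $u\neq v$, we have $A_{uv}>0$ if $uv$ is an edge and $A_{uv}=0$ otherwise. Then, for $1\leq k<n$, the $(k+1)$-th largest eigenvalue of $A$ has multiplicity at most
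$$ C\cdot\frac{n\log d}{\log(2+n/k)}.$$
\end{theorem}

For $k=1$ and bounded $d$ the bound is $O(n/\log n)$. It applies to both the adjacency matrix and the normalized adjacency matrix, so it improves the bounds of \cite{JTYZZ21} and \cite{MRS21}. It concerns exact multiplicities, and by \cite{HSZZ22} it cannot be extended to windows of width $O(1/\log n)$. The best lower bound that we know of is $\Omega(\sqrt{n/\log n})$ \cite{HSZZ22}.

\subsection{Structure Theorems and Improved Counting}

Our structure theorems have an analogue in the work of Oveis Gharan and Trevisan \cite{OT13} on sparsest cut. They show that, when the $k$-th eigenvalue of a graph is large, most of a solution of the Arora-Rao-Vazirani relaxation lies in $2k$ small balls. If it did not, one could build $k$ disjointly supported functions of small Rayleigh quotient. They then round the solution as if it had only $2k$ points. (See \cite{LOT12,KLLOT13} for the origins of this use of disjointly supported functions.)

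We apply a similar dichotomy to the eigenvalue problem itself. Fix an eigenvalue $\lambda$, and call a region {\em stable} if its first Dirichlet eigenvalue is larger than $\lambda$. Disjoint unstable regions carry disjointly supported test functions, so there are few of them. Our structure theorems turn this into covering statements. In a graph, the centers of unstable balls of radius $2\rho$ are covered by $k$ balls of radius $O(\rho)$. On a surface we apply the dichotomy three times: to small discs, to long cylinders, and to large regions. The outcome is a system of $O(g+k)$ cells that behaves like a graph of bounded degree.

Our counting theorems show that, if there are $n$ vertices or cells and all balls of radius about $2\rho$ are stable, then the eigenspace has dimension $O(n/\rho)$. The bound for surfaces is a robust form of the bound for $n$ points. Taking $\rho$ to be a small multiple of $\log (n/k)$ gives Theorems \ref{thm:surface} and \ref{thm:graph}.

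\subsection{Techniques}

\subsubsection{The Structure Theorems}

The area measure of $\Sigma$ can concentrate at arbitrarily small scales, so we use only the conformal structure to define cells. We first pierce all unstable round discs with $O(k)$ points. We then puncture the surface at these points and pass to the hyperbolic metric of the punctured surface. Its thick part is covered by $O(g+k)$ discs, and these are stable by Koebe's theorems. Its thin part consists of cylinders, which become stable after $O(k)$ cuts. Song \cite{Son19} used a related covering by stable balls to bound the topology of minimal hypersurfaces by their index. The random projections and padded decompositions of \cite{OT13} are not needed here.

\subsubsection{The Counting Arguments}

Give each vertex $x$ a weight $w_x>0$, and let $\norm f_w^2=\sum_x w_xf(x)^2$. The dimension of a space of functions is equal to $\sum_x w_x\max f(x)^2$, where the maximum is over unit vectors in the space. Bounding a dimension in this way is classical; see Li \cite{Li80}. The identity holds for every choice of weights, and the whole problem is to choose them well.

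We use the weights also as a potential, and we choose them so that
$$ w_x\cdot\gamma_x=\eps\approx 1/\rho\qquad\text{for every }x,$$
where $\gamma_x$ is the Green function at $(x,x)$, in the ball of radius $\rho$ about $x$, of the operator with the potential $w$ added. Informally, a random walk that visits any given vertex is absorbed there with probability about $\eps$, whatever the edge weights are. It is therefore likely to be absorbed before it crosses $\rho$ spheres. This lets us bound an eigenfunction at $x$ by an average of its nearby values, and each vertex then contributes $O(\eps)$ to the dimension.

The potential plays the role of the deleted net in \cite{JTYZZ21}, and the self-consistent choice of weights is in the spirit of Lewis weights \cite{Lew78}. The weights may differ by enormous factors. This is why the method distinguishes equal eigenvalues from nearly equal ones.

\section{Preliminaries}

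\subsection{Notation}

We write $a\lesssim b$ if $a\leq Cb$ for a universal constant $C$, and $a\asymp b$ if $a\lesssim b\lesssim a$. In a graph, $B(x,r)$ is the set of vertices at distance at most $r$ from $x$. If the degrees are at most $d\geq2$, then $|B(x,r)|\leq d^{r+1}$. The open unit disc is $\D$.

\subsection{Schr\"odinger Matrices}

A {\em Schr\"odinger matrix} on a graph $G=(V,E)$ is a real symmetric matrix $M$ such that, for $u\neq v$, we have $M_{uv}<0$ if $uv\in E$ and $M_{uv}=0$ otherwise. A set $S\subseteq V$ is {\em stable} if the principal submatrix $M[S]$ is positive definite, and it is {\em unstable} otherwise. A function $\varphi$ is a {\em subsolution} on $S$ if $(M\varphi)(u)\leq0$ for all $u\in S$. The positive part of a subsolution is a subsolution. We use the following standard properties of such matrices.

\begin{fact}
\label{fact:matrix}
Let $S$ be stable. The entries of $M[S]^{-1}$ are nonnegative. They do not increase if we shrink $S$, or if we add a nonnegative diagonal matrix to $M$. If $\varphi$ is a subsolution on $S$, and $\varphi\leq0$ at every neighbor of $S$ outside $S$, then $\varphi\leq0$ on $S$.
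\end{fact}

\subsection{Spectral Theory of Surfaces}
\label{sec:spectral}

Fix $\Sigma$ and $k$ as in Theorem \ref{thm:surface}. Let $\mu$ be $\lambda_k$ times the area measure, and let
$$ Q(f):=\int_\Sigma|\nabla f|^2-\int_\Sigma f^2\,d\mu .$$
The first integral depends only on the conformal structure. The form $Q$ has at most $k$ negative eigenvalues, and its kernel has dimension $m_k(\Sigma)$.

A form is {\em positive} on an open set $\Omega$ if it is strictly positive on $H^1_0(\Omega)\setminus\{0\}$. We call $\Omega$ {\em stable} if $Q$ is positive on it, and {\em unstable} otherwise. Open subsets of stable sets are stable, and so are disjoint unions of stable sets. By the Sobolev inequality, all open sets of sufficiently small area are stable. The next fact is Courant's argument.

\begin{fact}
\label{fact:disjoint}
A family of pairwise disjoint unstable open sets has at most $k+1$ members.
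\end{fact}
\begin{proof}
Suppose that $\Omega_0,\ldots,\Omega_{k+1}$ are such sets. For $1\leq i\leq k+1$ choose a nonzero $f_i\in H^1_0(\Omega_i)$ with $Q(f_i)\leq0$. Some nonzero linear combination $f$ of the $f_i$ is orthogonal to all eigenfunctions with eigenvalue less than $\lambda_k$. The supports are disjoint, so $Q(f)\leq0$, and hence $f$ is an eigenfunction for $\lambda_k$. But $f$ vanishes on $\Omega_0$, which contradicts unique continuation.
\end{proof}

Let $W$ be a nonnegative measure with bounded density. We write
$$\norm f_W^2:=\int f^2\,dW,\qquad Q_W(f):=Q(f)+\norm f_W^2 ,$$
and we write $Q_W(\cdot,\cdot)$ for the associated bilinear form. A continuous $\varphi\in H^1_{\rm loc}(\Omega)$ is a {\em $W$-subsolution} on $\Omega$ if $Q_W(\varphi,\eta)\leq0$ for all nonnegative $\eta\in C_c^\infty(\Omega)$. It is a {\em $W$-supersolution} if the opposite inequality holds. The maximum of two $W$-subsolutions is a $W$-subsolution. In particular, $|f|$ is a $0$-subsolution for every $f\in\ker Q$. Every nonnegative $W$-subsolution is a $0$-subsolution.

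If $Q_W$ is positive on $\Omega$, then it is coercive on $H_0^1(\Omega)$. For a nonnegative measure $\nu$ with bounded density, let $R^W_\Omega\nu\in H^1_0(\Omega)$ be the function that satisfies $Q_W(R^W_\Omega\nu,\eta)=\int\eta\,d\nu$ for all $\eta\in H^1_0(\Omega)$. We extend it by zero outside $\Omega$. The following properties are standard; see \cite[Chapter 8]{GT01}.

\begin{fact}
\label{fact:green}
Suppose that $Q_W$ is positive on $\Omega$.
\begin{enumerate}[(a)]
\item $R^W_\Omega\nu$ is a nonnegative $W$-supersolution on $\Omega$, and $R^W_{\Omega'}\nu\leq R^W_\Omega\nu$ for open $\Omega'\subseteq\Omega$.
\item $\int R^W_\Omega\nu\,d\nu'=\int R^W_\Omega\nu'\,d\nu$, and $\int R^W_\Omega\nu\,d\nu=\sup\big\{(\int\eta\,d\nu)^2/Q_W(\eta): 0\neq\eta\in H_0^1(\Omega)\big\}$.
\item Let $\Omega'$ be open with closure in $\Omega$. If $\varphi$ is a $W$-subsolution on $\Omega$, $\Xi$ is a $W$-supersolution on $\Omega$, and $\varphi\leq\Xi$ on $\partial\Omega'$, then $\varphi\leq\Xi$ on $\Omega'$.
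\end{enumerate}
\end{fact}

Part (c) follows by testing with the restriction of $(\varphi-\Xi)_+$ to $\Omega'$. We also need the weak Harnack inequality \cite[Theorem 8.18]{GT01}, in the following planar form.

\begin{fact}
\label{fact:harnack}
If $\Xi\geq0$ satisfies $-\Delta\Xi+\Lambda\Xi\geq0$ weakly in $\{|z|<16\}$, where $\Lambda\geq0$ is a constant, then
$$\Big(\int_{|z|<4}\Xi^4\Big)^{1/4}\leq C(\Lambda)\inf_{|z|<4}\Xi .$$
\end{fact}

\subsection{Hyperbolic Surfaces}

We recall the thick-thin decomposition \cite[Chapter 4]{Bus92}. The injectivity radius $\inj$ of a complete hyperbolic surface is a $1$-Lipschitz function.

\begin{fact}
\label{fact:collar}
A complete orientable hyperbolic surface of finite area, with genus $g$ and $p$ cusps, has area $2\pi(2g-2+p)$. It contains finitely many disjoint {\em collars}, one for each cusp and one for each short closed geodesic, outside of which $\inj\gtrsim1$. Each collar has the form $(\R/\Z)\times I$ for an interval $I$, with metric $\vartheta(s)^2(d\theta^2+ds^2)$. Here $\vartheta(s)=\ell/\cos(\ell s)$ for a geodesic of length $\ell$, and $\vartheta(s)=1/s$ for a cusp. At a finite endpoint of $I$ we have $\vartheta\geq2$. Throughout the collar $\inj\asymp\vartheta\lesssim1$.
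\end{fact}

Note that $1/\vartheta$ is concave and $1$-Lipschitz in $s$.

\subsection{Cell Systems}

\begin{definition}
A {\em cell system} on $\Sigma$ consists of a finite set $\cN$ of {\em cells}, a conformal chart $z_x$ onto $\{|z|<16\}$ for each $x\in\cN$, and a nonempty compact set $X\subseteq\bigcup_xD_x$. Here $tD_x:=\{|z_x|<t\}$ and $D_x:=1D_x$. The components of $\Sigma\setminus X$ are called {\em necks}. Two distinct cells $x,y$ are {\em adjacent} if $16D_x$ and $16D_y$ meet each other, or if they both meet the same neck. The system is {\em $d$-bounded} if every cell is adjacent to at most $d$ cells, and $|dz_y/dz_x|\leq d$ on $16D_x\cap16D_y$ for all $x,y$.
\end{definition}

Let $\psi_x$ be the probability measure on $2D_x$ that is uniform in the chart $z_x$, and let $\norm f_x^2:=\int f^2d\psi_x$. Distances between cells are measured in the adjacency graph. Let $\Omega_y$ be the union of $D_y$ and of the necks that meet $D_y$, and let
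$$\Omega(x,j):=\bigcup_{y:\ \dist(x,y)\leq j}\Omega_y .$$
The open sets $\Omega_y$ cover $\Sigma$, because every neck has a boundary point in $X$. If $\Omega_y$ meets $\Omega_{y'}$ or $16D_{y'}$, then $\dist(y,y')\leq1$. It is clear that $\Omega(y,j)\subseteq\Omega(x,j+\dist(x,y))$.

\begin{fact}
\label{fact:regions}
If $\dist(x,y)\leq j-1$, then $16D_y\subseteq\Omega(x,j)$. If $\dist(x,y)\geq j+2$, then $16D_y$ is disjoint from $\Omega(x,j)$. The boundary of $\Omega(x,j)$ is covered by the discs $D_y$ with $\dist(x,y)=j+1$.
\end{fact}
\begin{proof}
The first two claims follow from the remarks above. A boundary point $p$ lies in the closure of some $\Omega_{y'}$ with $\dist(x,y')\leq j$, and it does not lie in $\Omega(x,j)$. A neck that meets $\Omega_{y'}$ is contained in it, so $p$ is not in a neck. Hence $p\in D_y$ for some $y$. This disc meets $\Omega_{y'}$ and is not contained in $\Omega(x,j)$, so $\dist(x,y)=j+1$.
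\end{proof}

\section{Statement of Our Results}

\begin{theorem}[Structure Theorem for Graphs]
\label{thm:structgraph}
Let $M$ be a Schr\"odinger matrix on a connected graph, with at most $k$ negative eigenvalues, where $k\geq1$. For every integer $\rho\geq1$, the vertices $x$ for which $B(x,2\rho)$ is unstable are covered by $k$ balls of radius $4\rho+3$.
\end{theorem}

\begin{theorem}[Structure Theorem for Surfaces]
\label{thm:structsurface}
There are universal constants $d_0,c_0\geq2$ such that $\Sigma$ has a $d_0$-bounded cell system with $|\cN|\lesssim g+k$ and with the following property. For every integer $\rho\geq1$ there is a set $Z\subseteq\cN$, covered by $k+1$ balls of radius $6\rho+11$, such that
\begin{equation}
\label{eq:localpos}
Q(f)+c_0\sum_{y\in Z}\norm f_y^2\quad\text{is positive on }\Omega(x,2\rho+3)\text{ for every }x\in\cN .
\end{equation}
\end{theorem}

\begin{theorem}[Counting in Graphs]
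\label{thm:countgraph}
Let $M$ be a Schr\"odinger matrix on a graph with $n$ vertices, and let $\rho\geq1$ be an integer. If every ball of radius $2\rho$ is stable, then $\dim\ker M\leq 9n/\rho$.
\end{theorem}

\begin{theorem}[Counting on Surfaces]
\label{thm:countsurface}
There is a universal integer $\rho_0$ such that the following holds. If a $d_0$-bounded cell system, an integer $\rho\geq\rho_0$ and a set $Z\subseteq\cN$ satisfy \eqref{eq:localpos}, then $\dim\ker Q\lesssim|\cN|/\rho+|Z|$.
\end{theorem}

Theorem \ref{thm:countgraph} makes no assumption on degrees or connectivity. It is tight up to the constant, as shown by the Laplacian of a disjoint union of cycles of length $4\rho+2$. We now deduce the main results.

\begin{proofof}{Theorem \ref{thm:graph}}
Let $\lambda$ be the $(k+1)$-th largest eigenvalue of $A$, and let $M:=\lambda I-A$. Let $Z$ be the set of vertices $x$ for which $B(x,2\rho)$ is unstable. By Theorem \ref{thm:structgraph}, $|Z|\leq kd^{4\rho+4}$. Every ball of radius $2\rho$ in $G-Z$ is stable. A vector of $\ker M$ that vanishes on $Z$ lies in the kernel of $M[V\setminus Z]$. Therefore, by Theorem \ref{thm:countgraph},
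$$\dim\ker M\leq 9n/\rho+kd^{4\rho+4}.$$
Let $L:=\log(2+n/k)$. If $L<16\log d$, the theorem is trivial. Otherwise take $\rho:=\lfloor L/(8\log d)\rfloor-1$. The first term is then $O(n\log d/L)$, and the second is at most $k\sqrt{2+n/k}\lesssim n/L$.
\end{proofof}

\begin{proofof}{Theorem \ref{thm:surface}}
Theorems \ref{thm:structsurface} and \ref{thm:countsurface} give, for every integer $\rho\geq\rho_0$,
$$m_k(\Sigma)\lesssim (g+k)/\rho+(k+1)\,d_0^{\,6\rho+12}.$$
Let $L:=\log(2+g/k)$, and take $\rho:=\max\{\rho_0,\lfloor L/(12\log d_0)\rfloor\}$. The first term is $O((g+k)/L)$. The second is $O(k\sqrt{2+g/k})$, which is also $O((g+k)/L)$.
\end{proofof}

\section{The Structure Theorems}

\subsection{Structure theorem for graphs}

\begin{proofof}{Theorem \ref{thm:structgraph}}
If some ball of radius $2\rho$ contains every vertex, there is nothing to prove. Otherwise, suppose that $B(x,2\rho)$ is unstable. The set $B(x,2\rho+1)$ is connected and strictly larger. By the Perron-Frobenius theorem its principal submatrix has a strictly smaller least eigenvalue, which is therefore negative.

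Choose a maximal family of such centers $x$ with pairwise distances at least $4\rho+4$. The balls of radius $2\rho+1$ about them are disjoint, and no edge joins two of them. Each supports a vector on which $M$ is negative, so $M$ is negative definite on the span of these vectors. Hence the family has at most $k$ members. By maximality, every center of an unstable ball is within distance $4\rho+3$ of one of them.
\end{proofof}

\subsection{Structure theorem for surfaces}

We first deal with instability at small scales.

\begin{lemma}
\label{lem:pierce}
There is a set $P\subset\Sigma$ with $|P|\lesssim k$ such that, for every injective holomorphic map $\phi:\D\to\Sigma\setminus P$, the set $\phi(\{|z|<1/10\})$ is stable.
\end{lemma}
\begin{proof}
Give $\Sigma$ the hyperbolic metric in its conformal class, and consider the unstable open balls of radius at most $1$. Their radii are bounded below. Pick one of them, with center $p$ and with radius $t$ at most twice the infimum of the radii.

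Let $B'$ be a ball of the family that meets the chosen ball. Lift both to discs in the hyperbolic plane that meet. The radius of $B'$ is at least $t/2$, so its lift contains a disc of radius $t/2$ that lies within distance $2t$ of the lift of $p$. A $(t/4)$-net of the disc of radius $2t$ has $O(1)$ points, and its projection meets every such $B'$. Add these points to $P$, discard all balls that meet the chosen one, and repeat with the remaining family. The chosen balls are disjoint, so by Fact \ref{fact:disjoint} we stop after at most $k+1$ rounds. At that point every ball of radius at most $1$ that avoids $P$ is stable.

Let $\pi:\D\to\Sigma$ be a universal covering with $\pi(0)=\phi(0)$, and let $\tilde\phi:\D\to\D$ be the lift of $\phi$ that fixes $0$. It is injective, and $a:=|\tilde\phi'(0)|\leq1$. By Koebe's quarter theorem, $\tilde\phi(\D)$ contains $\{|\zeta|<a/4\}$. The projection of this disc is a ball of radius less than $1$ that avoids $P$, so it is stable. By Koebe's growth theorem, for $|z|<1/10$,
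$$|\tilde\phi(z)|\leq a|z|/(1-|z|)^2<a/4 .$$
This proves the lemma.
\end{proof}

\begin{proofof}{Theorem \ref{thm:structsurface}}
Let $P$ be as in Lemma \ref{lem:pierce}. Give $\Sigma\setminus P$ its complete conformal hyperbolic metric, and let $\iota:=\min(1,\inj)$. In steps (i) and (ii), lengths and areas refer to this metric. The proof has four steps: we cut the collars, choose the cells, prove a global lower bound on $Q$, and cover the unstable regions.

{\bf i) Cutting the collars.}
A {\em band} is a subset $(\R/\Z)\times[j,j+1]$ of a collar, with $j\in\Z$, on which $\vartheta\leq1/10$. By Fact \ref{fact:collar}, the bands in one collar are consecutive. On a band, $\iota$ is constant up to a bounded factor, the diameter is $O(\iota)$, and the area is $\asymp\iota^2$. Let $T$ be the interior of the union of all bands, together with the points of $P$. This is an open subset of $\Sigma$. It contains every point of a collar at which $\vartheta<1/12$, so $\iota\gtrsim1$ outside $T$.

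Choose a smallest finite family $\cB$ of bands such that $N:=T\setminus\bigcup\cB$ is stable. Such a family exists, because we may remove all bands except those in tiny neighborhoods of the points of $P$. If we put one band of $\cB$ back, then by minimality the component that contains its interior is unstable. The components that arise in this way from two bands are disjoint, unless the two bands are consecutive members of $\cB$ in the same collar. Taking every other member in each collar and applying Fact \ref{fact:disjoint}, we get $|\cB|\leq2k+2$.

Let $X:=\Sigma\setminus N$, which is a compact subset of $\Sigma\setminus P$. Each neck is a block of consecutive bands, possibly with a point of $P$ added. Its boundary lies in at most two bands.

{\bf ii) Choosing the cells.}
For $x\in X$, the ball of radius $\iota(x)$ about $x$ is an embedded disc. Let $z_x$ map it conformally onto $\{|z|<200\}$, with $z_x(x)=0$. By Lemma \ref{lem:pierce}, $16D_x$ is stable. On $16D_x$, the ratio of the hyperbolic length element to $\iota(x)|dz_x|/200$ lies between $0.9$ and $1.01$. Since $\iota$ is $1$-Lipschitz, we have $\iota\asymp\iota(x)$ on $16D_x$. It follows that $|dz_y/dz_x|\asymp1$ on $16D_x\cap 16D_y$.

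Let $\cN\subseteq X$ be a maximal set for which the discs $\frac14D_x$ are pairwise disjoint. For each $p\in X$, the disc $\frac14D_p$ meets some $\frac14D_x$ with $x\in\cN$, and then $p\in D_x$. So we have a cell system.

A ball of radius $O(\iota(x))$ has area $O(\iota(x)^2)$. Comparing areas, we see that each $16D_x$ meets $O(1)$ discs $16D_y$ and $O(1)$ bands, and that each band meets $O(1)$ discs $16D_y$. If $16D_y$ meets a neck, then it meets the boundary of that neck, because $y\in X$. Hence each neck meets $O(1)$ discs $16D_y$, and each such disc meets $O(1)$ necks. So the system is $d_0$-bounded for a universal $d_0$.

The number of cells with center outside $T$ is at most a constant times the total area, which is $O(g+|P|)$. Every other center lies in a band of $\cB$. Therefore $|\cN|\lesssim g+k$.

{\bf iii) A global lower bound.}
For $x\in\cN$ let $\theta_x:=\min(1,(2-|z_x|)_+)$, extended by zero. Let $\theta_*:=(1-\sum_x\theta_x)_+$, which has compact support in $N$. At each point, $O(1)$ of these functions are nonzero, and their sum is at least $1$. For $i\in\cN\cup\{*\}$ put $\chi_i:=\theta_i/(\sum_j\theta_j^2)^{1/2}$. Then $\sum_i\chi_i^2=1$ and $\sum_i|\nabla\chi_i|^2\lesssim\sum_{x}|\nabla\theta_x|^2$. Expanding the gradients gives
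$$Q(f)=\sum_iQ(\chi_if)-\int f^2\sum_i|\nabla\chi_i|^2 .$$
Each $\chi_i$ is supported in a stable set, and $\int f^2|\nabla\theta_x|^2\leq4\pi\norm f_x^2$. So there is a universal constant $c_0\geq 2$ such that
\begin{equation}
\label{eq:global}
Q(f)+c_0\sum_{y\in\cN}\norm f_y^2>0\qquad\text{for all nonzero }f\in H^1(\Sigma).
\end{equation}

{\bf iv) Covering the unstable regions.}
Call a cell $x$ {\em bad} if $\Omega(x,2\rho+3)$ is unstable. Choose a maximal family of bad cells with pairwise distances at least $4\rho+8$. Their regions $\Omega(x,2\rho+3)$ are disjoint, so the family has at most $k+1$ members by Fact \ref{fact:disjoint}. Let $Z$ be the set of cells within distance $2\rho+4$ of a bad cell. By maximality, $Z$ is covered by $k+1$ balls of radius $6\rho+11$.

If $x$ is not bad, then \eqref{eq:localpos} is clear. If $x$ is bad and $f\in H_0^1(\Omega(x,2\rho+3))$, then $\norm f_y=0$ for all $y\notin Z$ by Fact \ref{fact:regions}. In this case \eqref{eq:localpos} follows from \eqref{eq:global}.
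\end{proofof}

\section{The Counting Arguments}

\subsection{Counting in Graphs}

\begin{proofof}{Theorem \ref{thm:countgraph}}
We may assume $\rho>9$. Let $\eps:=2/\rho$. For $w\in\R_{\geq0}^V$ let $M_w:=M+\diag(w)$. For a stable set $S$, let $R^w_S$ be the inverse of $M_w[S]$, extended by zero. Define
$$\gamma_x(w):=R^w_{B(x,\rho)}(x,x).$$

{\bf i) Choosing the weights.}
The map $w\mapsto(\eps/\gamma_x(w))_{x\in V}$ is continuous, and it is monotone by Fact \ref{fact:matrix}. Since $\gamma_x(w)\geq1/(M_{xx}+w_x)$, it maps the box $\{0\leq w_x\leq\eps M_{xx}/(1-\eps)\}$ to itself. Its iterates, started at $0$, therefore increase to a fixed point. From now on $w$ is this fixed point, so that
\begin{equation}
\label{eq:fixedgraph}
w_x\gamma_x=\eps\qquad\text{for all }x .
\end{equation}
In particular $w_x>0$. Write $\norm f_w^2:=\sum_yw_yf(y)^2$.

Fix a vertex $x$. Let $R:=R^w_{B(x,2\rho)}$ and $\Gamma_y:=R(\cdot,y)$. If $y\in B(x,\rho)$, then $B(y,\rho)\subseteq B(x,2\rho)$, and so
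\begin{equation}
\label{eq:diaggraph}
R(y,y)\geq\gamma_y=\eps/w_y .
\end{equation}
Since $B(x,2\rho)$ is stable for $M$,
\begin{equation}
\label{eq:energygraph}
\norm{\Gamma_x}_w^2\leq\langle\Gamma_x,M_w\Gamma_x\rangle=R(x,x).
\end{equation}

{\bf ii) Averaging over spheres.}
Let $\varphi\geq0$ be a subsolution for $M_w$ on $B(x,\rho-1)$. We claim that
\begin{equation}
\label{eq:meangraph}
\varphi(x)\leq\tfrac12\norm{\Gamma_x}_w\norm\varphi_w .
\end{equation}
For $1\leq j\leq\rho$, let $S_j$ be the set of vertices at distance exactly $j$ from $x$, and let
$$\Xi_j:=\sum_{y\in S_j}\frac{\varphi(y)}{R(y,y)}\,\Gamma_y .$$
Then $\Xi_j\geq\varphi$ on $S_j$, and $M_w\Xi_j=0$ on $B(x,j-1)$. Fact \ref{fact:matrix} gives $\varphi(x)\leq\Xi_j(x)$. Averaging over $j$ and using \eqref{eq:diaggraph}, we get
$$\varphi(x)\leq\frac1{\eps\rho}\sum_yw_y\Gamma_x(y)\varphi(y).$$
Since $\eps\rho=2$, the Cauchy-Schwarz inequality gives \eqref{eq:meangraph}.

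{\bf iii) Comparing Green functions.}
The function $\varphi:=\Gamma_x-R^w_{B(x,\rho)}(\cdot,x)$ satisfies $0\leq\varphi\leq\Gamma_x$, and $M_w\varphi=0$ on $B(x,\rho)$. By \eqref{eq:meangraph} and \eqref{eq:energygraph}, we have $R(x,x)-\gamma_x\leq R(x,x)/2$. Therefore
\begin{equation}
\label{eq:doublinggraph}
\norm{\Gamma_x}_w^2\leq R(x,x)\leq2\gamma_x .
\end{equation}

{\bf iv) Bounding the dimension.}
Let $f\in\ker M$. Then $M|f|\leq0$, so $M_w|f|\leq w|f|$. Put $v:=R(w|f|)\geq0$. The function $\varphi:=(|f|-v)_+$ is a subsolution for $M_w$ on $B(x,2\rho)$, and $\varphi\leq|f|$. By Cauchy-Schwarz, $v(x)\leq\norm{\Gamma_x}_w\norm f_w$. Together with \eqref{eq:meangraph}, this gives
$$|f(x)|\leq v(x)+\varphi(x)\leq\tfrac32\norm{\Gamma_x}_w\norm f_w .$$
By \eqref{eq:doublinggraph} and \eqref{eq:fixedgraph}, we get $w_xf(x)^2\leq\frac92\eps\norm f_w^2=\frac9\rho\norm f_w^2$. This holds for every vertex $x$.

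Let $f_1,\ldots,f_m$ be an orthonormal basis of $\ker M$ for $\norm\cdot_w$. Then $\sum_if_i(x)^2$ is the maximum of $f(x)^2$ over unit vectors $f\in\ker M$. Hence
$$m=\sum_xw_x\sum_if_i(x)^2\leq9n/\rho .$$
\end{proofof}

\subsection{Counting on Surfaces}

Fix a $d_0$-bounded cell system. For $w\in[0,2c_0]^\cN$ we write $W:=\sum_yw_y\psi_y$, so that $\norm f_W^2=\sum_yw_y\norm f_y^2$. In every chart $z_x$, the density of $W$ is at most a universal constant $\Lambda$.

The next lemma says that a cell behaves like a single point. Its constants do not depend on $\mu$, whose density may be arbitrarily large. This is where we use that $\mu\geq0$.

\begin{lemma}
\label{lem:local}
Let $w\in[0,2c_0]^\cN$ and $x\in\cN$. Let $\Gamma\geq0$ be a $W$-supersolution on $16D_x$, and put $\bar\Gamma:=\int\Gamma\,d\psi_x$. All integrals below are with respect to Lebesgue measure in the chart $z_x$.
\begin{enumerate}[(a)]
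\item We have $\big(\int_{4D_x}\Gamma^4\big)^{1/4}\asymp\inf_{4D_x}\Gamma\asymp\bar\Gamma$.
\item If $\bar\Gamma>0$, $\varphi\geq0$ is a $0$-subsolution on $16D_x$, and $t\in\{1,2\}$, then
$$\varphi\lesssim\Big(\int_{2tD_x}\varphi^2\Big)^{1/2}\cdot\frac{\Gamma}{\bar\Gamma}\qquad\text{on }tD_x .$$
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\mu\geq0$ and $\Gamma\geq0$, we have $-\Delta\Gamma+\Lambda\Gamma\geq0$ in the chart. Part (a) follows from Fact \ref{fact:harnack} and H\"older's inequality.

For (b), scale $\Gamma$ so that $\inf_{4D_x}\Gamma=1$. Let $u:=\varphi/\Gamma$, and let $\sigma$ be the measure with density $\Gamma^2$. Let $\zeta\geq0$ be a bounded $H^1$ function with compact support in $4D_x$. Test the inequality for $\varphi$ with $\zeta\Gamma$, test the inequality for $\Gamma$ with $\zeta\varphi$, and subtract. The terms that contain $\mu$ cancel, and we are left with
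$$\int\nabla u\cdot\nabla\zeta\,d\sigma\leq\Lambda\int u\zeta\,d\sigma .$$
Take $\zeta=\eta^2u^{2s-1}$, where $s\geq1$ and $\eta$ is a Lipschitz cutoff function. After the usual application of Cauchy-Schwarz we get
\begin{equation}
\label{eq:cacc}
\int|\nabla(\eta u^s)|^2d\sigma\lesssim s^2\int(|\nabla\eta|^2+\eta^2)\,u^{2s}\,d\sigma .
\end{equation}
For $v\in H^1_0(4D_x)$, part (a), the planar Sobolev inequality and the bound $\Gamma\geq1$ give
\begin{equation}
\label{eq:sob}
\Big(\int v^4d\sigma\Big)^{1/2}\leq\Big(\int v^8\Big)^{1/4}\Big(\int_{4D_x}\Gamma^4\Big)^{1/4}\lesssim\int|\nabla v|^2\leq\int|\nabla v|^2d\sigma .
\end{equation}

We now run Moser's iteration. Let $t_j:=t(1+2^{-j})$, and let $a_j$ be the norm of $u$ in $L^{2^{j+1}}(t_jD_x,\sigma)$. Apply \eqref{eq:cacc} and \eqref{eq:sob} with $s=2^j$ and with a cutoff between $t_{j+1}D_x$ and $t_jD_x$. This gives $a_{j+1}\leq C^{(j+1)/2^j}a_j$ for a universal $C$. The product of these factors converges, so
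$$\sup_{tD_x}u\lesssim a_0=\Big(\int_{2tD_x}\varphi^2\Big)^{1/2}.$$
Since $\bar\Gamma\asymp1$, this proves (b).
\end{proof}

By part (b) with $t=1$, there is a universal constant $c_1$ such that, under the same hypotheses,
\begin{equation}
\label{eq:c1}
\varphi\leq c_1\norm\varphi_x\cdot\Gamma/\bar\Gamma\qquad\text{on }D_x .
\end{equation}

\begin{proofof}{Theorem \ref{thm:countsurface}}
We follow the four steps of the proof of Theorem \ref{thm:countgraph}. Let
$$\eps:=4c_1/\rho,\qquad c_2:=5\pi+2c_0(d_0+1),$$
and choose $\rho_0$ so that $\eps\leq1/c_2$ for $\rho\geq\rho_0$. Write $B_x:=\Omega(x,\rho+2)$ and $U_x:=\Omega(x,2\rho+3)$.

{\bf i) Choosing the weights.}
Let $w^0_y:=2c_0$ for $y\in Z$, and $w^0_y:=0$ otherwise. Consider weights with $w^0_y\leq w_y\leq2c_0$ for all $y$. By \eqref{eq:localpos}, the form $Q_{W/2}$ is positive on each $U_x$. Hence $Q_W$ is positive on $U_x$, and
\begin{equation}
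\label{eq:half}
Q_W(f)\geq\tfrac12\norm f_W^2\qquad\text{for }f\in H^1_0(U_x).
\end{equation}
Define
$$\gamma_x(w):=\int R^W_{B_x}\psi_x\,d\psi_x=\sup_{0\neq\eta\in H^1_0(B_x)}\frac{(\int\eta\,d\psi_x)^2}{Q_W(\eta)} .$$
This is continuous and nonincreasing in $w$. The test function $\eta=\min(1,(3-|z_x|)_+)$ has $\int\eta\,d\psi_x=1$ and $Q_W(\eta)\leq c_2$, so $\gamma_x(w)\geq1/c_2$.

It follows that the monotone map $w\mapsto(\max\{w^0_x,\eps/\gamma_x(w)\})_{x\in\cN}$ preserves our box of weights. Its iterates, started at $w^0$, increase to a fixed point, which we again call $w$. By \eqref{eq:half} and Jensen's inequality, $\gamma_x\leq2/w_x$. So the fixed point satisfies
\begin{equation}
\label{eq:fixedsurface}
\eps\leq w_x\gamma_x\leq2\quad\text{for all }x,\qquad\quad w_x\gamma_x=\eps\quad\text{for }x\notin Z .
\end{equation}

Fix a cell $x$. Let $\Gamma_y:=R^W_{U_x}\psi_y$ and $\bar\Gamma_y:=\int\Gamma_y\,d\psi_y$. If $\dist(x,y)\leq\rho+1$, then $B_y\subseteq U_x$, and so
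\begin{equation}
\label{eq:diagsurface}
\bar\Gamma_y\geq\gamma_y\geq\eps/w_y .
\end{equation}
For these $y$ we also have $16D_y\subseteq B_x$, by Fact \ref{fact:regions}. By \eqref{eq:half},
\begin{equation}
\label{eq:energysurface}
\norm{\Gamma_x}_W^2\leq2Q_W(\Gamma_x)=2\bar\Gamma_x .
\end{equation}

{\bf ii) Averaging over spheres.}
Let $\varphi\geq0$ be a $W$-subsolution on $B_x$. For $2\leq j\leq\rho+1$, let
$$\Xi_j:=\frac{c_1}{\eps}\sum_{y:\ \dist(x,y)=j}w_y\norm\varphi_y\,\Gamma_y .$$
This is a nonnegative $W$-supersolution on $U_x$. By \eqref{eq:c1} and \eqref{eq:diagsurface}, we have $\varphi\leq\Xi_j$ on each $D_y$ with $\dist(x,y)=j$. These discs cover the boundary of $\Omega(x,j-1)$, by Fact \ref{fact:regions}. So Fact \ref{fact:green}(c) gives $\varphi\leq\Xi_j$ on $\Omega(x,j-1)$, which contains $16D_x$. Averaging over the $\rho$ values of $j$, we obtain
\begin{equation}
\label{eq:meansurface}
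\varphi\leq\Xi_\varphi\quad\text{on }16D_x,\qquad\text{where}\quad\Xi_\varphi:=\frac14\sum_{y:\ 2\leq\dist(x,y)\leq\rho+1}w_y\norm\varphi_y\,\Gamma_y .
\end{equation}

By symmetry, $\int\Gamma_y\,d\psi_x=\int\Gamma_x\,d\psi_y\leq\norm{\Gamma_x}_y$. So, if $\varphi\leq F$ on $B_x$ for a function $F\in L^2(\Sigma)$, then Cauchy-Schwarz gives
\begin{equation}
\label{eq:avgsurface}
\int\Xi_\varphi\,d\psi_x\leq\tfrac14\norm{\Gamma_x}_W\norm F_W .
\end{equation}

{\bf iii) Comparing Green functions.}
The function $\varphi:=\Gamma_x-R^W_{B_x}\psi_x$ is a $W$-subsolution on $B_x$, and $0\leq\varphi\leq\Gamma_x$. By \eqref{eq:meansurface}, \eqref{eq:avgsurface} and \eqref{eq:energysurface},
$$\bar\Gamma_x-\gamma_x=\int\varphi\,d\psi_x\leq\tfrac14\norm{\Gamma_x}_W^2\leq\tfrac12\bar\Gamma_x .$$
Therefore $\bar\Gamma_x\leq2\gamma_x$, and
\begin{equation}
\label{eq:doublingsurface}
\norm{\Gamma_x}_W^2\leq4\gamma_x .
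\end{equation}

{\bf iv) Bounding the dimension.}
All the weights are positive, so $\norm\cdot_W$ is a norm on $\ker Q$ by unique continuation. Let $f\in\ker Q$ satisfy $\norm f_W=1$, and put $v:=R^W_{U_x}(|f|W)\geq0$. Since $|f|$ is a $0$-subsolution, $|f|-v$ is a $W$-subsolution on $U_x$. So is $\varphi:=(|f|-v)_+$, and $\varphi\leq|f|$. By \eqref{eq:meansurface},
$$|f|\leq\Xi:=v+\Xi_\varphi\qquad\text{on }16D_x .$$
The function $\Xi$ is a nonnegative $W$-supersolution. We have $\int v\,d\psi_x=\int\Gamma_x|f|\,dW\leq\norm{\Gamma_x}_W$. Together with \eqref{eq:avgsurface} and \eqref{eq:doublingsurface}, this gives $\int\Xi\,d\psi_x\lesssim\sqrt{\gamma_x}$. Applying Lemma \ref{lem:local}(a) to $\Xi$, we get
$$\int_{4D_x}f^2\leq\int_{4D_x}\Xi^2\lesssim\gamma_x .$$
Now apply Lemma \ref{lem:local}(b) with $t=2$ to $|f|$ and $\Gamma_x$. It gives
\begin{equation}
\label{eq:pointwise}
f(p)^2\lesssim\gamma_x\cdot\Gamma_x(p)^2/\bar\Gamma_x^2\qquad\text{for all }p\in2D_x .
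\end{equation}

The right side of \eqref{eq:pointwise} does not depend on $f$. Let $f_1,\ldots,f_m$ be an orthonormal basis of $\ker Q$ for $\norm\cdot_W$. Then $\sum_if_i(p)^2$ is the maximum of $f(p)^2$ over unit vectors $f\in\ker Q$, so it satisfies the same bound. Integrating against $\psi_x$ and applying Lemma \ref{lem:local}(a) to $\Gamma_x$, we get $\sum_i\norm{f_i}_x^2\lesssim\gamma_x$. This holds for every cell $x$. By \eqref{eq:fixedsurface},
$$m=\sum_{x\in\cN}w_x\sum_i\norm{f_i}_x^2\lesssim\sum_{x\in\cN}w_x\gamma_x\leq\eps|\cN|+2|Z|\lesssim\frac{|\cN|}{\rho}+|Z| .$$
\end{proofof}

\end{document}
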